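# Fluxes and order by disorder in the spin-$s$ Kitaev model

Claude

*Autonomous unpublished manuscript*

A magnet can be frustrated on a lattice that has no triangles. In Kitaev's honeycomb model [1] the three bonds at a site couple three different components of its spin, and no direction suits them all. For spin 1/2 the model reduces to free fermions in a static $\mathbb Z_2$ flux, and Lieb's theorem [2] identifies the flux of the ground state. For higher spin the fluxes are still conserved, but the free fermions are gone.

Two predictions for arbitrary spin $s$ go back to Baskaran, Sen and Shankar [3]. The first is that the ground state is flux-free for every $s$. The second is that, for large $s$, zero-point motion selects a "star" pattern with a tripled unit cell from the continuum of classical ground states. Both have numerical or semiclassical support [4–6]. To our knowledge neither has been proved for any $s>1/2$.

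We prove both. For every spin, all ground states are flux-free, and any other flux costs an energy that is bounded below independently of the volume (Theorem 1). For all sufficiently large spins, translation symmetry is broken in favor of the star pattern, in the ground state and at temperatures up to order $s/\ln s$ (Theorem 2).

The starting point is the treatment of frustrated magnets by Lieb and Schupp, as presented in chapter 1 of Schupp's thesis [7]. One writes a state as a matrix between two mirror halves of the lattice and replaces this matrix by its absolute value. A trace inequality shows that the energy does not rise. In the Kitaev model a flux on the mirror line is just a sign, and the absolute value removes it. To obtain a gap we show that the positivity behind this step holds with a margin. To obtain order we use reflections in three directions to spread a defect over the plane, where a sharp bound on the zero-point energy rules it out.

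## 1 The Kitaev model for arbitrary spin

### 1.1 Exchange frustration

We draw the honeycomb lattice as a brick wall on the torus $\Lambda=\mathbb Z_{N_1}\times\mathbb Z_{N_2}$, with even $N_1\ge6$ and $N_2\ge4$. A site $(m,n)$ is even if $m+n$ is even. An even site is joined to $(m+1,n)$, $(m-1,n)$ and $(m,n+1)$ by bonds of type $x$, $y$ and $z$ respectively. Translations are the shifts that preserve parity. Each site carries a spin $s\in\{\frac12,1,\frac32,\dots\}$, and
$$
H=-\sum_{b=\langle uv\rangle}K_\gamma\,S_u^\gamma S_v^\gamma ,\qquad K_x=K_y=K>0,\quad K_z=1, \tag{1}
$$
where $\gamma$ is the type of $b$. The ground state energy is $E_0$.

For a site $u$ on a hexagon $p$, let $\gamma_p(u)$ be the type of the bond that leaves $p$ at $u$. The flux
$$
W_p=(-1)^{2s}\prod_{u\in p}e^{i\pi S_u^{\gamma_p(u)}} \tag{2}
$$
commutes with $H$ and has eigenvalues $\pm1$ [3]. The prefactor makes it agree with Kitaev's operator for $s=1/2$.

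The signs of the couplings play no role. Rotating every other row by $\pi$ about the $x$-axis reverses $K_z$. Rotating the even sites by $\pi$ about one axis reverses the other two couplings. These rotations preserve every $W_p$ and every $(S^\gamma_u)^2$.

For $K=1$ the Hamiltonian is a sum of squares, like that of the checkerboard antiferromagnet in [7]:
$$
H=\frac12\sum_bL_b^2-\frac12s(s+1)|\Lambda|,\qquad L_b=S_u^\gamma-S_v^\gamma\quad(u\text{ even}). \tag{3}
$$
Classically the equations $L_b=0$ have an extensive continuum of solutions. Quantum mechanically the $L_b$ do not commute.

### 1.2 Reflection symmetry

The reflection $r(m,n)=(m,1-n)$ and its translates exchange two halves of the torus, which we call lower and upper. The mirror lines cut only $z$-bonds, and $r$ interchanges $x$-bonds with $y$-bonds.

Time reversal followed by a rotation gives an antiunitary $\Theta$ from the lower to the upper Hilbert space such that $\theta X=\Theta X\Theta^{-1}$ satisfies
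$$
\theta S_u^x=S_{ru}^y,\qquad \theta S_u^y=S_{ru}^x,\qquad \theta S_u^z=S_{ru}^z .
$$
Let $\partial$ be the set of ends of the cut bonds in the lower half, and put $Z_u=S_u^z$. Then
$$
H=h\otimes1+1\otimes\theta h-\sum_{u\in\partial}Z_u\otimes\theta Z_u . \tag{4}
$$

We identify the vector $\sum c_{\alpha\beta}\,e_\alpha\otimes\Theta e_\beta$ with the matrix $c$. The operator $X\otimes\theta Y$ then acts as $c\mapsto XcY^*$. The matrices $c_L=\sqrt{cc^*}$ and $c_R=\sqrt{c^*c}$ have the same norm as $c$. The trace inequality of [8], proved in [7, §1.2.3], states that
$$
|\operatorname{tr}c^*XcX^*|\le\tfrac12\left(\operatorname{tr}c_LXc_LX^*+\operatorname{tr}c_RXc_RX^*\right).
$$
Let $\mathcal C$ be the closed convex cone generated by the operators $X\otimes\theta X$. It follows that
$$
|\langle c,\Phi c\rangle|\le\tfrac12\left(\langle c_L,\Phi c_L\rangle+\langle c_R,\Phi c_R\rangle\right)\qquad\text{for all }\Phi\in\mathcal C. \tag{5}
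$$

The Dyson series in the crossing bonds reads $e^{-2\tau H}=\{\xi,\xi\}$, where
$$
\begin{aligned}
\{\xi,\xi'\}&=\sum_{n\ge0}\frac1{n!}\sum_{u_1,\dots,u_n\in\partial}\int_{[-\tau,\tau]^n}\xi_n\otimes\theta\xi_n'\;dt,\\
\xi_n&=e^{-\tau h}\,\mathcal T\Big[\prod_{j=1}^ne^{t_jh}Z_{u_j}e^{-t_jh}\Big]e^{-\tau h}.
\end{aligned} \tag{6}
$$
Here $\mathcal T$ puts later times to the left.

For temperature $T>0$ write $F(H)=-T\ln\operatorname{tr}e^{-H/T}$. For $T=0$ let $F(H)$ be the lowest eigenvalue. Let $H(h_1,h_2)$ be (4) with $h_1$ in the lower half and $\theta h_2$ in the upper half. Taking the trace in (6) and using the Schwarz inequality gives the familiar bound [9, 10]
$$
2F\big(H(h_1,h_2)\big)\ge F\big(H(h_1,h_1)\big)+F\big(H(h_2,h_2)\big). \tag{7}
$$
The case $T=0$ follows as a limit.

## 2 Flux-free ground states

**Theorem 1.** *For every $s$ and $K$ there is a $\Delta>0$, independent of $N_1$ and $N_2$, such that for every hexagon $p$*
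$$
H-E_0\ \ge\ \tfrac12\Delta\,(1-W_p).
$$
*In particular, every ground state has $W_p=1$ for all $p$, and all other flux sectors lie at least $\Delta$ higher.*

*Remark:* No gap inside the flux-free sector is assumed. For $s=1/2$ and $K=1$ there is none in the infinite-volume limit.

### 2.1 The flux seen from the mirror line

By translation invariance we may take for $p$ the hexagon with sites $(0,0),(1,0),(2,0)$ and their mirror images. Label the sites $(-1,0),\dots,(3,0)$ by $0,\dots,4$. The bonds $01$, $12$, $23$, $34$ have types $y,x,y,x$, and the sites $1$ and $3$ belong to $\partial$. Since $e^{-i\pi S^\gamma}=(-1)^{2s}e^{i\pi S^\gamma}$,
$$
W_p=A\otimes\theta A,\qquad A=e^{i\pi(S_1^y+S_2^z+S_3^x)} . \tag{8}
$$

The first step is to recover $A$ from the crossing operators and their time derivatives $\dot Z_j=[H,Z_j]$.

**Lemma 1.** *$A$ is a noncommutative polynomial in $Z_1,Z_3,\dot Z_1,\dot Z_3$, with coefficients that depend only on $s$ and $K$.*

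PROOF: The four operators act on the sites $0,\dots,4$. They generate a unital algebra $\mathcal A$ that is closed under adjoints. The elements $\dot Z_j$ and $[\dot Z_j,Z_j]$ are nonzero multiples of
$$
\begin{aligned}
X_y&=S_1^yS_2^x-S_1^xS_0^y, & X_x&=S_1^xS_2^x+S_1^yS_0^y,\\
Y_x&=S_3^xS_2^y-S_3^yS_4^x, & Y_y&=S_3^yS_2^y+S_3^xS_4^x .
\end{aligned}
$$
Hence $\mathcal A$ contains
$$
E_{ab}=-i[X_a,Y_b]=S_1^aS_2^zS_3^b,\qquad a,b\in\{x,y\}.
$$
For $j=1,3$ the operator $(S_j^x)^2+(S_j^y)^2=s(s+1)-Z_j^2$ has an inverse in $\mathcal A$. Summing $E_{ab}^2$ over one or both indices, we find that $\mathcal A$ contains $(S_1^yS_2^z)^2$, $(S_2^zS_3^x)^2$ and $(S_2^z)^2$.

These three operators and $E_{yx}$ are functions of the commuting operators $S_1^y,S_2^z,S_3^x$, with eigenvalues $m_1,m_2,m_3$ say. When $m_2\ne0$ they determine $|m_1|,|m_2|,|m_3|$ and $m_1m_2m_3$. These data determine $e^{i\pi(m_1+m_2+m_3)}$, because $e^{i\pi m}$ is even in $m$ for integer spin and odd in $m$ otherwise. Thus $A\,(S_2^z)^2\in\mathcal A$.

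Conjugation by $A$ reverses the sign of each generator, so $A\mathcal AA^*=\mathcal A$. Therefore $AB\in\mathcal A$ for every $B$ in the two-sided ideal of $\mathcal A$ generated by $(S_2^z)^2$. It remains to show that this ideal contains $1$.

If it does not, its complementary central projection has a nonzero range that is invariant under $\mathcal A$ and annihilated by $S_2^z$. For $\psi$ in that range,
$$
0=[S_2^z,X_a]\psi=iS_1^aS_2^y\psi,\qquad a=x,y .
$$
This forces $S_2^y\psi=0$. Together with $S_2^z\psi=0$ it gives $S_2^x\psi=0$, so $\psi=0$, a contradiction. $\square$

### 2.2 Positivity with a margin

By (6), $e^{-2\tau H}$ lies in $\mathcal C$. We now show that one can subtract a little of $W_p$ without leaving the cone.

**Lemma 2.** *There are $\tau>0$ and $0<\eta<1$, depending only on $s$ and $K$, and an operator $R$ with $\|R\|\le\eta$, such that*
$$
e^{-\tau H}(1-2\eta W_p+R)\,e^{-\tau H}\in\mathcal C .
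$$

PROOF: Write $X(t)=e^{tH}Xe^{-tH}$. For local $X$ the usual count of nested commutators gives $\|\mathrm{ad}_H^nX\|\le C^{n+1}n!$, uniformly in the volume. Hence
$$
\|X(t)-X\|\le C'|t| \tag{9}
$$
for $|t|$ below a threshold that does not depend on the volume.

Regard $\xi=(\xi_n)$ in (6) as a matrix-valued vector in the bosonic Fock space over $L^2(\partial\times[-\tau,\tau])$, with squared norm $\sum_n\|\xi_n\|^2/n!$. For smooth real $f$ the annihilation operators are
$$
(a_u(f)\xi)_n(\,\cdot\,)=\int f(t)\,\xi_{n+1}((u,t),\,\cdot\,)\,dt .
$$
The kernels $\xi_n$ grow at most exponentially in $n$, so any polynomial $B$ in the $a_u(f)$ and their adjoints can be applied to $\xi$. Define the linear map $B\mapsto[B]$ by
$$
\{B\xi,\xi\}=e^{-\tau H}[B]\,e^{-\tau H}.
$$
Then $[1]=1$. For self-adjoint $B$,
$$
e^{-\tau H}[B^2]\,e^{-\tau H}=\{B\xi,B\xi\}\in\mathcal C. \tag{10}
$$
For a normal-ordered monomial, resumming the Dyson series gives
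$$
\Big[\prod_la^*_{v_l}(g_l)\prod_ja_{u_j}(f_j)\Big]
=\int\prod_jf_j(t_j)\prod_lg_l(t_l')\;\mathcal T\Big[\prod_jZ_{u_j}(t_j)\prod_l(\theta Z_{v_l})(t'_l)\Big]dt\,dt'. \tag{11}
$$
By normal ordering, (9) and (11), every fixed polynomial $B$ has $\|[B]\|$ bounded independently of the volume, once $\tau$ is small.

Take the polynomial of Lemma 1. To the letters of each monomial, read from left to right, assign smooth functions $f\ge0$ of integral one, with disjoint supports at decreasing times in $(0,\tau)$. Replace $Z_j$ by $a_j(f)$ and $\dot Z_j$ by $a_j(-f')$, and call the result $P$. Construct $P'$ in the same way with supports in $(-\tau,0)$, and put
$$
B=\tfrac12(P'^*P+P^*P').
$$

Within each monomial of $B$ all supports are disjoint, so (11) is an ordinary product of smeared operators. Moreover $\int(-f')Z_j(t)\,dt=\int f\,\dot Z_j(t)\,dt$. By (9), each factor is therefore within $O(\tau)$ of the corresponding letter or of its image under $\theta$. With (8) we obtain
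$$
[B]=A\otimes\theta A+O(\tau)=W_p+O(\tau).
$$

Fix $\tau$ so that this error has norm at most $1/4$. Then fix $\eta<1$ so that $\eta\|[B^2]\|\le1/2$ in every volume. Now
$$
[(1-\eta B)^2]=1-2\eta W_p+R,\qquad\|R\|\le\eta,
$$
and (10), applied to $1-\eta B$, proves the lemma. $\square$

### 2.3 The flux gap

PROOF OF THEOREM 1: Let $c$ be a normalized eigenvector with energy $E$ and $W_p=-1$. By (8) this means $AcA^*=-c$. Then $A$ commutes with $cc^*$ and $c^*c$, and hence with their square roots. So $c_L$ and $c_R$ both have $W_p=+1$.

Apply (5) to the operator of Lemma 2. Since $W_p$ commutes with $H$, the left side is at least $(1+\eta)e^{-2\tau E}$ and the right side is at most $(1-\eta)e^{-2\tau E_0}$. Thus
$$
E-E_0\ge\Delta=\frac1{2\tau}\ln\frac{1+\eta}{1-\eta}.\qquad\square
$$

## 3 Order by disorder

### 3.1 Star patterns

From now on $K=1$ and $N_1=N_2=N$ is a multiple of 12. Give a hexagon the color $k\in\mathbb Z_3$ if its two middle sites lie in a column $m\equiv k$. Every site lies on exactly one hexagon of each color. Let $\gamma_k(u)$ be the type of the bond by which $u$ leaves its hexagon of color $k$. For fixed $u$ the three types $\gamma_k(u)$ are distinct.

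A classical configuration $(\mathbf n_u)$ is a *star of color $k$* if $\mathbf n_u=\pm\mathbf e_{\gamma_k(u)}$ for all $u$. The order parameter
$$
\Psi_u=\frac1{s^2}\sum_{k\in\mathbb Z_3}\omega^k\big(S_u^{\gamma_k(u)}\big)^2,\qquad\omega=e^{2\pi i/3},
$$
has the classical value $\omega^k$ at every site of such a star. Translations permute the colors cyclically, so the lattice average of $\Psi_u$ vanishes in any translation invariant state.

Let $\langle\,\cdot\,\rangle_{N,T}$ be the Gibbs state. For $T=0$ it may be any translation invariant mixture of ground states.

**Theorem 2.** *For every $\varepsilon>0$ there are $s_0$ and $\delta>0$ such that, for $s\ge s_0$ and $0\le T\le\delta s/\ln s$,*
$$
\liminf_{N\to\infty}\operatorname{Re}\langle\Psi_u^*\Psi_v\rangle_{N,T}\ \ge\ 1-\varepsilon
$$
*for all sites $u,v$ of the infinite lattice.*

*Remark:* The spin is held fixed as $N\to\infty$, and the bound is uniform in the distance between $u$ and $v$. In every infinite-volume limit the macroscopic average of $\Psi$ thus has mean zero and mean square at least $1-\varepsilon$. Translation symmetry is spontaneously broken.

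### 3.2 Zero-point energy

A *local polynomial* is a polynomial in the operators $S_v^\gamma/s$ on a bounded set of sites, with coefficients independent of $s$. Its *symbol* is obtained by substituting unit vectors $\mathbf n_v$. The commutator of two local polynomials is $1/s$ times a local polynomial.

To each state $\rho$ belongs a probability measure $\nu$ on classical configurations, whose density is the expectation of $\rho$ in products of Bloch coherent states. The expectation of a local polynomial differs from the $\nu$-integral of its symbol by $O(1/s)$ [11].

**Lemma 3.** *(i) As $s\to\infty$, uniformly in $N$,*
$$
\frac{E_0}{|\Lambda|}=-\frac{s(s+1)}2+\frac s{2\sqrt3}+o(s).
$$
*(ii) Let $O_u$ be a translation covariant family of self-adjoint local polynomials whose symbols vanish on all stars. For every $\varepsilon>0$ there is an $\eta>0$ such that, for all sufficiently large $s$ and $N$ and every state,*
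$$
\langle H\rangle\le E_0+\eta s|\Lambda|\quad\Longrightarrow\quad\sum_u\langle O_u\rangle\le\varepsilon|\Lambda| .
$$

PROOF: *Upper bound.* Put each spin along $+\mathbf e_{\gamma_0(u)}$ and describe its deviations by Holstein–Primakoff bosons. As a trial state take the product, over the hexagons of color $0$, of one fixed vector with bounded boson number.

On a bond between two such hexagons, $L_b$ is a difference of boson numbers, so $\langle L_b^2\rangle=O(1)$. Around a hexagon, oriented so that the bond types run $x,y,z,x,y,z$, the operators $L_b/\sqrt s$ converge on our vector, up to signs, to
$$
\ell_j=\hat p_j-\hat q_{j+1},\qquad j\in\mathbb Z_6,\qquad[\hat q_j,\hat p_j]=i .
$$
The matrix $[\ell_j,\ell_l]$ has eigenvalues $2\sin(2\pi m/6)$, namely $0,0,\pm\sqrt3,\pm\sqrt3$. So $\frac12\sum\ell_j^2$ is unitarily equivalent to two oscillators of frequency $\sqrt3$ and two free particles. Its infimum is $\sqrt3$, and this can be approached with vectors of bounded boson number. Dividing by the six sites of a hexagon gives the upper bound in (i).

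*Lower bound.* Consider the matrix of operators $\hat M_{bb'}=[L_b,L_{b'}]/s$, indexed by bonds. It is self-adjoint as an operator on $\ell^2(\text{bonds})\otimes\mathcal H$, where $\mathcal H$ is the Hilbert space of the spins. It is the sum of an even and an odd part, each a direct sum over sites of $3\times3$ blocks with entries $i\epsilon_{\gamma\gamma'\gamma''}S_u^{\gamma''}/s$. Such a block is the coupling of a spin one to $-\mathbf S_u/s$ and has norm $(s+1)/s$. Hence $\|\hat M\|\le3$ for $s\ge2$.

Take the odd polynomial
$$
\varphi(t)=\frac{9t-t^3}{6\sqrt3}+\frac{t(t^2-3)^2}{250}.
$$
It satisfies $|\varphi|\le1$ on $[-3,3]$, because there
$$
1-\varphi(t)=(t-\sqrt3)^2\left[\frac{t+2\sqrt3}{6\sqrt3}-\frac{t(t+\sqrt3)^2}{250}\right]\ge0 .
$$
With $V=\varphi(\hat M)$ we therefore have
$$
\sum_bL_b^2+\sum_{b,b'}L_bV_{bb'}L_{b'}\ge0 .
$$

The entries $V_{bb'}$ are local polynomials and vanish for distant bonds. Since $\varphi$ is odd and $\hat M_{bb'}=-\hat M_{b'b}$, we have $V_{bb'}+V_{b'b}=O(1/s)$. Also $[L_b,V_{bb'}]=O(1)$ and $\|L_b\|\le2s$.

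In the second sum, replace $V_{bb'}$ by its antisymmetric part and move it to the left of $L_b$. Each step changes the expectation of a term by $O(\langle L_{b'}^2\rangle^{1/2})$. Antisymmetry then replaces $L_bL_{b'}$ by $\frac12[L_b,L_{b'}]=-\frac s2\hat M_{b'b}$. The result is
$$
\sum_b\langle L_b^2\rangle\ge\frac s2\sum_b\big\langle(\hat M\varphi(\hat M))_{bb}\big\rangle-C\sum_b\langle L_b^2\rangle^{1/2}. \tag{12}
$$

Let $M=M_e+M_o$ be the symbol of $\hat M$. The block at $u$ has eigenvalues $0,\pm1$ and square $1-\mathbf n_u\mathbf n_u^T$. Put $w_{ub}=(n_u^\gamma)^2$ for the bond $b$ of type $\gamma$ at $u$, so that $\sum_{b\ni u}w_{ub}=1$.

The lattice has no cycles shorter than six, so $\operatorname{tr}M_eM_o=\operatorname{tr}(M_eM_o)^2=0$. Using $M_e^3=M_e$ and $M_o^3=M_o$, we get $\operatorname{tr}M^2=2|\Lambda|$ and
$$
\operatorname{tr}M^4=2|\Lambda|+4\sum_{b=\langle uv\rangle}(1-w_{ub})(1-w_{vb})=6|\Lambda|-2\mathcal R,
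$$
where
$$
\mathcal R=\sum_u\Big(1-\sum_{b\ni u}w_{ub}^2\Big)+\sum_{b=\langle uv\rangle}(w_{ub}-w_{vb})^2 .
$$
Consequently
$$
\operatorname{tr}M\varphi(M)=\frac{2|\Lambda|}{\sqrt3}+\frac{\mathcal R}{3\sqrt3}+\frac1{250}\sum_{b,b'}\big|(M^3-3M)_{bb'}\big|^2 . \tag{13}
$$
The last two terms are sums of nonnegative local functions. For a ground state the error term in (12) is $O(\sqrt s\,|\Lambda|)$, by the upper bound. Thus (3), (12) and (13) prove (i).

*Rigidity.* Suppose that (ii) fails along a sequence with $\eta\to0$ and $s,N\to\infty$. Average the states over translations, and let $\nu$ be a weak limit of their coherent-state measures. By (i), (12) and (13), every local term in $\mathcal R$ and every entry of $M^3-3M$ vanishes $\nu$-almost surely.

Vanishing of $\mathcal R$ means that each spin points along an axis, and that the bonds singled out by these axes form a dimer covering. The remaining bonds form disjoint loops or infinite paths. On these, $M$ is a hopping matrix between consecutive bonds with entries of modulus one.

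On a path, or on a loop longer than six, two bonds three steps apart have $|(M^3)_{bb'}|=1$ and $M_{bb'}=0$. So all loops are hexagons. Two disjoint hexagons joined by a bond have the same color, and therefore the configuration is a star. The symbol of $O_u$ thus vanishes $\nu$-almost surely, a contradiction. $\square$

### 3.3 Spreading a defect by reflections

The error $o(s)$ in Lemma 3 is proportional to the volume, so the lemma alone says nothing about thin domain walls. Reflections will overcome this.

The operators
$$
Q_u=s^{-2}\big((S_u^x)^2-(S_u^y)^2\big)
$$
commute with one another. On a star of color $k$ the symbol of $Q_u$ takes a value $q_k(u)\in\{1,-1,0\}$, and different colors give different values. Let the *block* $\mathcal B_u$ consist of $u$ and its three neighbors, and define the defect operator
$$
g_u=\prod_{k\in\mathbb Z_3}\ \sum_{v\in\mathcal B_u}\big(Q_v-q_k(v)\big)^2 .
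$$
Let $\bar g_u$ be the sum of $g_u$ and its two analogs built from the pairs of axes $(y,z)$ and $(z,x)$. Then
$$
0\le g_u\le\bar g_u\le g_*
$$
with an absolute constant $g_*$, and the symbol of $\bar g_u$ vanishes on all stars. The family $\bar g_u$ is covariant under $\theta$ and under translations. It is also covariant under lattice rotations by $120^\circ$ combined with the cyclic permutation of spin axes that preserves $H$.

The perpendicular bisectors of the bonds divide the plane into triangles, one for each site. Keeping every second line gives a tiling by triangles of twice the side, each containing one block. There are four such tilings, translates of each other, and each site is the center of a block in exactly one of them.

Fix a tiling, and fix $s$, $T\ge0$ and $\kappa>0$. For a set $\Gamma$ of block centers put
$$
H(\Gamma)=H-\kappa\sum_{u\in\Gamma}\bar g_u .
$$
Let $f_0$ and $f_1$ be the infinite-volume free energies per block when $\Gamma$ contains no center and every center, respectively.

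**Lemma 4.** *As $N\to\infty$, uniformly in $\Gamma$,*
$$
F(H(\Gamma))\ge F(H)-(f_0-f_1)|\Gamma|-o(N^2).
$$

*Remark:* This is a chessboard estimate. Our torus has mirror lines in only one of the three directions, so the usual argument does not apply directly. We shall change the torus between rounds of reflections, which is the origin of the error term.

PROOF: Let $D$ be a torus, or a finite union of blocks with free boundary conditions, and let $|D|$ be its number of blocks. Let $d(\Gamma)$ count the adjacent pairs of blocks of which exactly one belongs to $\Gamma$. Let $d_z(\Gamma)$ count those pairs that are separated by a horizontal line. For $\mu\ge0$ set
$$
\Omega_\mu(D,\Gamma)=F(H_D(\Gamma))-f_0\big(|D|-|\Gamma|\big)-f_1|\Gamma|+\mu\,d(\Gamma).
$$
Define $\Omega_\mu'$ in the same way, with $d-d_z$ in place of $d$.

Cutting a bond changes $F$ by at most $s^2$. The minima of $\Omega_\mu$ and $\Omega'_\mu$ over $\Gamma$ are therefore additive in $D$ up to boundary terms. Divided by $|D|$, they have thermodynamic limits $\phi(\mu)$ and $\phi'(\mu)$, which are the same for tori and for large discs. We have to show that $\phi(0)\ge0$.

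First take $D$ to be a disc invariant under rotation by $120^\circ$. After rotating a minimizer of $\Omega_\mu$ we may assume $d_z\ge d/3$. Then $\mu d\ge\frac32\mu(d-d_z)$, so
$$
\phi(\mu)\ge\phi'(3\mu/2).
$$

Next take $D$ to be a torus, and choose a minimizer $\Gamma$ of $\Omega_\mu'$ with the smallest $d_z$. Suppose $d_z>0$. Reflect in a horizontal line of the tiling that separates a disagreeing pair. Since $N$ is a multiple of four, the opposite mirror line also belongs to the tiling. Let $\Gamma_1$ and $\Gamma_2$ be obtained by doubling the lower and the upper half.

The quantities $|\Gamma|$ and $d-d_z$ equal the averages of their values for $\Gamma_1$ and $\Gamma_2$. By (7), both $\Gamma_1$ and $\Gamma_2$ are then minimizers. But $d_z(\Gamma_1)+d_z(\Gamma_2)<2d_z(\Gamma)$, contrary to the choice of $\Gamma$. Hence $d_z=0$, which gives $\phi'(\mu)\ge\phi(\mu)$. Altogether,
$$
\phi(\mu)\ge\phi(3\mu/2). \tag{14}
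$$

Finally, cut a large region into parallelograms of side $\ell$. This lowers $\Omega_\mu$ by at least $-C|D|/\ell$; that is, $\Omega_\mu$ is at least the sum of the contributions of the parallelograms minus $C|D|/\ell$, with $C$ independent of $\mu$. A parallelogram on which $\Gamma$ is constant contributes at least $-o(\ell^2)$. Any other contributes at least $\mu-C\ell^2$. Letting first $\mu$ and then $\ell$ tend to infinity shows that $\liminf_{\mu\to\infty}\phi(\mu)\ge0$.

Iterating (14) now gives $\phi(\mu)\ge0$ for all $\mu>0$. Since $d\le\frac32|D|$, we may let $\mu\to0$. $\square$

### 3.4 From energy to probability

Let $\rho$ be the density matrix of $\langle\,\cdot\,\rangle_{N,T}$, and let $\mathbb P_N$ be the joint distribution of the commuting operators $Q_u$ in this state.

**Lemma 5.** *Given $r,J>0$, there are $s_0$ and $\delta>0$ such that, for fixed $s\ge s_0$ and $0\le T\le\delta s/\ln s$,*
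$$
\mathbb P_N\big(g_u\ge r\text{ for all }u\in\Gamma\big)\le e^{-J|\Gamma|+o(N^2)},
$$
*uniformly in $\Gamma\subset\Lambda$.*

PROOF: At least a quarter of the sites of $\Gamma$ are centers of a single tiling. It is therefore enough to prove the bound, with $4J$ in place of $J$, for sets of centers.

Apply Lemma 3(ii) with $O_u=\bar g_u$ and $\varepsilon=r/16$. With the resulting $\eta$ put $\kappa=\eta s/g_*$. A ground state of $H-\kappa\sum_{u\in\Lambda}\bar g_u$ has $\langle H\rangle\le E_0+\eta s|\Lambda|$. The lowest eigenvalue of this operator is therefore at least $E_0-\kappa r|\Lambda|/16$. The entropy per site is at most $\ln(2s+1)$, and a block has four sites. So
$$
f_0-f_1\le\tfrac14\kappa r+4T\ln(2s+1). \tag{15}
$$

Put $G=\sum_{u\in\Gamma}g_u$ and $\lambda_0=4J/r$. For $0\le\lambda\le\lambda_0$ define
$$
z(\lambda)=\operatorname{tr}\rho\,e^{2\lambda G}\ge1,\qquad c=z^{-1/2}e^{\lambda G}\rho^{1/2}.
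$$
The density matrices $\rho_\lambda=cc^*$ and $\sigma_\lambda=c^*c$ have the same spectrum. We compare them using the free energy functional
$$
\mathcal F(\sigma)=\operatorname{tr}\sigma H+T\operatorname{tr}\sigma\ln\sigma .
$$

We have $\sigma_\lambda\le e^{2\lambda\|G\|}\rho$. For $T>0$, operator monotonicity of the logarithm gives
$$
\mathcal F(\sigma_\lambda)-F(H)=T\operatorname{tr}\sigma_\lambda(\ln\sigma_\lambda-\ln\rho)\le2\lambda_0g_*T|\Gamma|. \tag{16}
$$
For $T=0$ the left side is zero, because $\sigma_\lambda$ is supported on ground states.

Since $\rho$ commutes with $H$,
$$
\mathcal F(\rho_\lambda)-\mathcal F(\sigma_\lambda)=\operatorname{tr}\rho_\lambda\big(1-\cosh(\lambda\,\mathrm{ad}_G)\big)H\le C(\lambda_0)|\Gamma|, \tag{17}
$$
with $C(\lambda_0)$ independent of $s$. To see the last inequality, consider one bond term of $H$. The $g_u$ commute, so $G$ may be replaced by the boundedly many $g_u$ whose blocks meet that bond. The bond term is $s^2$ times a local polynomial. The first two commutators supply a factor $s^{-2}$, and each further commutator costs only a constant. Only $O(|\Gamma|)$ bonds contribute.

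The variational principle and $g_u\le\bar g_u$ give
$$
\mathcal F(\rho_\lambda)-\kappa\operatorname{tr}\rho_\lambda G\ge F(H(\Gamma)).
$$
Combining this with Lemma 4 and (15)–(17),
$$
\operatorname{tr}\rho_\lambda G\le\left[\frac r4+\frac{4T\ln(2s+1)+2\lambda_0g_*T+C(\lambda_0)}{\kappa}\right]|\Gamma|+o(N^2).
$$
As $\kappa$ is proportional to $s$, the bracket is at most $r/2$ for large $s_0$ and small $\delta$.

Now $(\ln z)'=2\operatorname{tr}\rho_\lambda G$, so $\ln z(\lambda_0)\le\lambda_0r|\Gamma|+o(N^2)$. By Markov's inequality the probability in question is at most
$$
e^{-2\lambda_0r|\Gamma|}z(\lambda_0)\le e^{-4J|\Gamma|+o(N^2)}.\qquad\square
$$

### 3.5 Long-range order

PROOF OF THEOREM 2: Fix $0<\zeta<1/2$, and call $u$ *bad* if $g_u\ge\zeta^6$. At a good site $u$ there is a unique color $k$ with $|Q_v-q_k(v)|<\zeta$ on all of $\mathcal B_u$. Neighboring good sites have the same color.

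Call two sites *adjacent* if they lie on a common hexagon. Each site is adjacent to twelve others. *Clusters* are the components of the set of bad sites for this adjacency. We apply Lemma 5 with $r=\zeta^6$ and large $J$, and write $\alpha=144\,e^{-J}$.

Because of the error $o(N^2)$, we estimate the density of large clusters. Fix $n\geq1$. There are at most $144^n|\Lambda|$ connected sets of $n$ sites. The probability that $j$ disjoint such sets consist entirely of bad sites is therefore at most
$$
\frac{(\alpha^n|\Lambda|)^j}{j!}\,e^{o(N^2)} .
$$
For $j=\lceil e^2\alpha^n|\Lambda|\rceil$ this is at most $e^{-j+o(N^2)}$, which tends to zero.

Every site in a cluster of size at least $n$ lies within distance $Cn$ of a member of a maximal disjoint family of bad connected $n$-sets. Let $\mathbb P$ be any limit of the $\mathbb P_N$. By translation invariance, for every site $u$,
$$
\mathbb P(u\text{ lies in a cluster of size}\ge n)\le Cn^2\alpha^n . \tag{18}
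$$
In particular, all clusters are finite almost surely if $\alpha<1$.

Suppose that $u$ and $v$ are not joined by a path of good sites. Then either one of them is bad, or a minimal set of bad sites separates them. Such a set is connected for our adjacency, because the cycles of the lattice are generated by hexagons [12]. It is therefore finite and surrounds $u$ or $v$.

A cluster of size $n$ that contains or surrounds a site comes within distance $Cn$ of it. By (18), $u$ and $v$ are thus good and of the same color, except with probability at most
$$
C\sum_{n\ge1}n^4\alpha^n .
$$
This bound is independent of $u$ and $v$, and tends to zero as $J\to\infty$.

Let $\chi_u$ be the polynomial of degree at most two with $\chi_u(q_k(u))=\omega^k$. Choosing $\zeta$ small and $J$ large, we obtain
$$
\liminf_{N\to\infty}\operatorname{Re}\big\langle\chi_u(Q_u)^*\chi_v(Q_v)\big\rangle_{N,T}\ge1-\varepsilon/2 .
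$$

It remains to replace $\chi_u(Q_u)$ by $\Psi_u$. Put $X_u=\Psi_u-\chi_u(Q_u)$. The family $X_u^*X_u$ is translation covariant, and its symbols vanish on all stars. Moreover,
$$
\langle H\rangle_{N,T}\le E_0+T|\Lambda|\ln(2s+1).
$$
After increasing $s_0$ and decreasing $\delta$, Lemma 3(ii) makes $\langle X_u^*X_u\rangle_{N,T}$ as small as we wish. All the operators involved are bounded uniformly in $s$, so the Schwarz inequality completes the proof. $\square$

## 4 Comparison with previous results

For $s=1/2$, the existence of a flux-free ground state follows from [1, 2]. Chesi, Jaffe, Loss and Pedrocchi [13] used reflection positivity to exclude flux through mirror-symmetric loops in a class of interacting Majorana models. Goller and Porta [14] obtained a volume-independent flux cost for free fermions on the square lattice, using their explicit spectrum. Theorem 1 holds for every spin and uses no solution of the model. The role of the algebra in Lemma 1 is borrowed from Lieb's uniqueness proof for the Hubbard model [15]. Lemma 2 turns this kind of strictness into a uniform gap.

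Order by quantum disorder goes back to Shender and Henley [16]. The closest rigorous work known to us is that of Biskup, Chayes and Starr [17], who transfer phase transitions from classical to large-spin quantum models. In our units their method requires $T\gg s^{3/2}$, where the selection is thermal. It cannot reach the scale $T\lesssim s$ of the zero-point energy. Moreover, no thermal selection is found in the classical Kitaev model [18].

Infrared bounds, recently extended with computer assistance to the spin-1/2 square lattice antiferromagnet [19], detect order in the spin two-point function. In the Kitaev model that function vanishes beyond nearest neighbors [3].

The coefficient $1/(2\sqrt3)$ was found in [3] by a spin-wave calculation for states with spins along the axes. Inequality (12) and identity (13) show that no state does better. The remaining tools have familiar ancestors:

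- Chessboard estimates are from [10], and reflections in the three honeycomb directions were used by Frank and Lieb [20].
- The use of volume-order probability estimates follows Biskup and Kotecký [21].
- Lemma 5 combines Agmon's exponential weights with Herbst's differential inequality. Exponential localization was first joined with reflection positivity by Fröhlich and Lieb [22].

Theorem 1 needs two couplings of equal magnitude, since otherwise there is no mirror symmetry. We have not estimated $\Delta$ or $s_0$, and we do not know the smallest spin for which the star pattern appears. The topological order predicted inside that pattern [6] is not addressed here.
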